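\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{convention}{Convention}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\covol}{\operatorname{covol}}

\begin{document}
\title[A countability principle]{A countability principle in Diophantine approximation on fractals}
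\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a measure on the $m\times n$ real matrices that does not concentrate near a hyperplane at any scale. No self-similarity or invariance is assumed. We prove that for all but countably many unimodular lattices $\Lambda$, the diagonal trajectory of $u_A\Lambda$ is dense for $\mu$-almost every $A$. Hence only countably many translates or projective images of $\mu$ give positive mass to the badly approximable or Dirichlet improvable matrices. In particular, the sum of a uniformly perfect set and an uncountable set of reals never consists of badly approximable numbers. These results follow from a single averaging principle: the $\mu$-random trajectories issued from any sufficiently large finite set of lattices are nearly equidistributed on average. The principle also shows that almost every point of a Cantor set with independent digits has an equidistributed trajectory, even when the bases and digit distributions vary from place to place and the set is distorted by a $C^1$ diffeomorphism. The proof combines martingales with polynomial divergence and uses no measure classification theorem.
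\end{abstract}
\maketitle
\tableofcontents

\part{Introduction}

\section{Readers' guide}

The results are stated in Section~\ref{s:main}, and the averaging principle behind them in Section~\ref{s:principle}. Part~\ref{p:applications} derives the results from the principle, with the help of two lemmas from Part~\ref{p:diffuse}. Parts~\ref{p:diffuse} and~\ref{p:proof} prove the principle and do not depend on Part~\ref{p:applications}. A reader who wants the main idea should go to Lemma~\ref{l:drift} and Section~\ref{s:counting}.

\section{Conventions and notation}

\begin{convention}
We fix $m,n\geq1$ and put $d=m+n$. The space of real $m\times n$ matrices is $\MM$. The norm of a matrix is the largest absolute value of an entry. A $d\times d$ matrix $h$ has blocks $h_{11},h_{12},h_{21},h_{22}$, with $h_{12}\in\MM$.
\end{convention}

\begin{convention}
We write $G=\SL_d(\R)$, and $X=G/\SL_d(\Z)$ for the space of unimodular lattices, with a Riemannian metric induced by a right-invariant one on $G$. The length of a shortest nonzero vector of $\Lambda$ is $\lambda_1(\Lambda)$. The integral $\int\phi$ is taken against the $G$-invariant probability measure on $X$. We put
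\[
g_t=\begin{bmatrix}e^{t/m}I_m&\\&e^{-t/n}I_n\end{bmatrix},\qquad
u_A=\begin{bmatrix}I_m&A\\&I_n\end{bmatrix},\qquad U=\{u_A:A\in\MM\}.
\]
It is convenient to rescale time by setting $a_t=g_{t(mn/d)\log2}$, so that $a_tu_Aa_{-t}=u_{2^tA}$.
\end{convention}

\begin{convention}
For $\phi\in C_c(X)$, $T>0$ and $x\in X$ we write
\[
\Err_T(\phi,x)=\left|\frac1T\int_0^T\phi(a_tx)\,dt-\int\phi\right|.
\]
The lattice $x$ is \emph{generic} if $\Err_T(\phi,x)\to0$ as $T\to\infty$ for every $\phi\in C_c(X)$. It is \emph{generic along} a sequence $T_j\to\infty$ if this holds for $T=T_j$. In either case $(g_tx)_{t\geq 0}$ enters every nonempty open set at arbitrarily large times.
\end{convention}

\begin{convention}
Unless we say otherwise, constants implied by $\lesssim$, $\gtrsim$ and $O(\cdot)$ depend only on $m$, $n$ and the constant $c$ of Definition~\ref{d:diffuse}. Probability spaces are standard, so that regular conditional distributions exist.
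\end{convention}

\section{Statements of main results}\label{s:main}

By Dani's correspondence \cite{Dani}, the Diophantine properties of a matrix $A$ can be read from the trajectory $(g_tu_A\Z^d)_{t\geq0}$. The matrix is badly approximable when the trajectory is bounded, and singular when it diverges. If $A$ is Dirichlet improvable, then the trajectory eventually avoids a nonempty open set \cite{KW2}. None of this happens for Lebesgue almost every $A$. The variational principle of Das, Fishman, Simmons and Urba\'nski \cite{DFSU} computes the dimension of the set of matrices with any prescribed pattern of excursions to the cusp. Like Schmidt's earlier work \cite{Schmidt1,Schmidt2}, it uses a game to build Cantor sets on which every trajectory is atypical.

The opposite problem is to start from a fractal and ask whether its typical points have typical trajectories. Kleinbock, Lindenstrauss and Weiss \cite{KLW} showed that purely geometric hypotheses on a measure exclude very good approximation. The Cantor sets just mentioned show that such hypotheses cannot exclude bad approximation, and the known results in that direction use some invariance of the measure. Einsiedler, Fishman and Shapira \cite{EFS} treated measures invariant under multiplication by an integer, and Hochman and Shmerkin \cite{HS} a wide class of dynamically defined measures on the line. Simmons and Weiss \cite{SW}, building on Benoist and Quint \cite{BQ}, treated self-similar measures on $\MM$. For self-similar measures there are now effective results and analogues of Khintchine's theorem \cite{KL,BHZ}; see \cite{HL} for a recent application.

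Our main point is that geometry alone does suffice, apart from countably many positions of the fractal.

\subsection{Diffuse measures}

\begin{definition}\label{d:diffuse}
Let $0<c\leq1$. A random matrix $A\in\MM$ is \emph{$c$-diffuse} if there are a filtration $(\FF_p)_{p\geq0}$ and $\FF_p$-measurable matrices $A_p$, with $A_0=0$, such that the rescaled remainders $\xi_p=2^p(A-A_p)$ almost surely satisfy
\begin{equation}\label{e:diffuse}
\|\xi_p\|\leq 1/c,\qquad \Var\big(\ell(\xi_p)\mid\FF_p\big)\geq c\|\ell\|^2
\end{equation}
for all $p$ and all linear functionals $\ell$ on $\MM$. The law of such a matrix is called a \emph{$c$-diffuse}, or simply \emph{diffuse}, measure.
\end{definition}

Thus $\FF_p$ reveals about $p$ binary digits of each entry, and the remaining digits are uncertain in every direction. Their distribution may depend on the past in any way.

Recall that a probability measure $\mu$ is \emph{absolutely friendly} if there are $C,\alpha>0$ such that $\mu(2B)\leq C\mu(B)$ and $\mu(B\cap H^{(\eta r)})\leq C\eta^\alpha\mu(B)$. Here $B$ is any ball of radius $r\leq1$ centered in the support, and $H^{(\eta r)}$ is the $\eta r$-neighborhood of any affine hyperplane $H$. Ahlfors regular measures of dimension greater than $mn-1$ are examples. A nonempty closed set $E\subset\R$ is \emph{uniformly perfect} if there is $\beta>0$ such that for all $x\in E$ and $0<r\leq1$, some $y\in E$ satisfies $\beta r\leq|x-y|\leq r$. We check in Lemma~\ref{l:examples} that compactly supported absolutely friendly measures are diffuse, and that every uniformly perfect set carries a diffuse measure. The name comes from the hyperplane diffuse sets of \cite{BFKRW}.

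\subsection{Countably many exceptions}

\begin{theorem}\label{t:countable}
Let $\mu$ be a diffuse measure on $\MM$. For all but countably many $\Lambda\in X$, there is a sequence $T_j\to\infty$ along which $u_A\Lambda$ is generic for $\mu$-almost every $A$. In particular, for these $\Lambda$ the trajectory $(g_tu_A\Lambda)_{t\geq0}$ is dense in $X$ for $\mu$-almost every $A$.
\end{theorem}

The same statement for almost every $\Lambda$ is an easy consequence of ergodicity and Fubini's theorem. The content of Theorem~\ref{t:countable} is the size of the exceptional set.

Each $h\in G$ defines a projective transformation of $\MM$,
\[
\pi_h(A)=(h_{11}+Ah_{21})^{-1}(h_{12}+Ah_{22}).
\]
These transformations include all translations and positive dilations.

\begin{theorem}\label{t:projective}
Let $\mu$ be a diffuse measure on $\MM$. For all but countably many $h\in G$, and for $\mu$-almost every $A$, the matrix $\pi_h(A)$ has a dense trajectory. In particular it is neither badly approximable nor Dirichlet improvable.
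\end{theorem}

Schmidt \cite{Schmidt1} proved that any countable family of translates of the set of badly approximable numbers has an intersection of full dimension. The next result shows how differently uncountable families behave.

\begin{corollary}\label{c:sumset}
If $E\subset\R$ is uniformly perfect and $F\subset\R$ is uncountable, then $E+F$ contains an irrational number with unbounded partial quotients.
\end{corollary}

\begin{remark}
Countability is best possible. The numbers in $(0,1)$ whose partial quotients are all $1$ or $2$ form a uniformly perfect set, and all its rational translates consist of badly approximable numbers.

The results also have no analogue for digit expansions. Let $E$ be the set of numbers in $[0,1]$ with only the digits $0$ and $1$ in base $4$. Then $E$ is uniformly perfect and uncountable, but no point of $E+E$ has a dense orbit under multiplication by $4$ modulo $1$.
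\end{remark}

\subsection{Convolutions and independent digits}

When a measure is an average of many translates of one diffuse measure, there are no exceptional lattices.

\begin{theorem}\label{t:convolution}
Let $\mu$ be a diffuse measure and $\nu$ any non-atomic probability measure on $\MM$. Then for every $\Lambda\in X$ and $\phi\in C_c(X)$,
\[
\lim_{T\to\infty}\int\Err_T(\phi,u_A\Lambda)\,d(\mu*\nu)(A)=0.
\]
\end{theorem}

For sums of independent terms the convergence holds almost surely, and it survives smooth distortion.

\begin{theorem}\label{t:moran}
Fix $0<c\leq1/2$. Let $\rho_1=1$ and $c\leq\rho_{j+1}/\rho_j\leq1-c$ for all $j\geq 1$. Let $\eta_1,\eta_2,\ldots$ be independent random elements of $\MM$ such that $\|\eta_j\|\leq1/c$ and $\Var\ell(\eta_j)\geq c\|\ell\|^2$ for all $j$ and all linear functionals $\ell$. Put
\[
A=\sum_{j\geq1}\rho_j\eta_j.
\]
Then for every $C^1$ diffeomorphism $\Phi$ of $\MM$ and every $\Lambda\in X$, the lattice $u_{\Phi(A)}\Lambda$ is almost surely generic.
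\end{theorem}

For example, take any bounded sequence of integer bases $b_j\geq2$ and any sets $D_j\subset\{0,\ldots,b_j-1\}$ with at least two elements. Choose $\eta_j\in D_j$ uniformly and independently. Then $\sum_j\eta_j/(b_1\cdots b_j)$ almost surely has a generic trajectory, so its continued fraction obeys the Gauss statistics (see \cite{SW} for this last implication). The results of \cite{SW} concern identically distributed random similarities, whose contraction ratios may be unequal. Theorem~\ref{t:moran} requires no relation between different scales.

\section{The averaging principle}\label{s:principle}

Everything in Section~\ref{s:main} will be deduced from the following statement.

\begin{theorem}[Averaging principle]\label{t:principle}
For all $0<c\leq1$, $\phi\in C_c(X)$ and $\epsilon>0$ there is $K_0$ with the following property. If $K\geq K_0$, if $\Lambda_1,\ldots,\Lambda_K\in X$ are distinct, and if $\mu$ is $c$-diffuse, then
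\[
\frac1K\sum_{k=1}^K\int\Err_T(\phi,u_A\Lambda_k)\,d\mu(A)\leq\epsilon
\]
for all sufficiently large $T$. The threshold for $T$ can be chosen independently of $\mu$, and uniformly over any compact set of $K$-tuples of distinct lattices.
\end{theorem}

The proof follows the $K$ trajectories driven by one random matrix $A$. Since $K$ is large, at most times two of them are close. Close trajectories then separate in the direction of $U$, by an amount that is a quadratic function of the next few digits of $A$. On the other hand, a martingale argument shows that those digits usually have almost no influence on the distribution of either trajectory at the time of separation. The two facts are compatible only if that distribution is nearly $U$-invariant, and this gives equidistribution.

Obtaining invariance from the polynomial divergence of nearby orbits is Ratner's idea \cite{Ratner}. Its use with a singular measure along $U$ goes back to the low entropy method of Lindenstrauss \cite{Lindenstrauss,EKL}, and our argument is also related to the exponential drift of \cite{BQ}. Those arguments concern invariant or stationary measures. Here there is no such measure to start from. We find nearby orbits by the pigeonhole principle, and we replace the ergodic theorem by an energy increment argument of the kind used in \cite{Tao}.

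\section{Directions to further research}

Our results leave several natural problems open.

\subsection{Measures of positive dimension}
We need uncertainty at every scale, and the proof does not work under the weaker assumption of positive dimension.

\begin{question}
If $F\subset\R$ is uncountable and $E+F$ consists of badly approximable numbers, must $E$ have Hausdorff dimension zero?
\end{question}

\subsection{Rates}
Lemma~\ref{l:drift} is proved by compactness, so we obtain no bound for $K_0$ and no Khintchine theorem. Is $K_0$ polynomial in $1/\epsilon$ when $\phi$ is smooth?

\subsection{Weights}
We use that $g_t$ expands all of $U$ at one rate. We do not treat general diagonal flows, and we make no progress on the variational principle for such flows in the standard metric, which is asked for in \cite{DFSU} (see also \cite{Solan}).

\part{Proof of main theorems using the averaging principle}\label{p:applications}

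\section{Proof of Theorems \ref{t:countable} and \ref{t:projective} and of Corollary \ref{c:sumset}}

\begin{proof}[Proof of Theorem \ref{t:countable}]
Let $(\phi_i)_{i\geq1}$ be dense in the unit ball of $C_c(X)$ for the supremum norm, and put
\[
D_T(\Lambda)=\sum_i2^{-i}\int\Err_T(\phi_i,u_A\Lambda)\,d\mu(A).
\]
Fix $\epsilon>0$ and apply Theorem~\ref{t:principle} to finitely many of the $\phi_i$. We obtain $K$ such that any $K$ distinct lattices satisfy $\frac1K\sum_kD_T(\Lambda_k)\leq\epsilon$ for large $T$. So fewer than $K$ lattices satisfy $\liminf_TD_T(\Lambda)>\epsilon$. Hence $\liminf_TD_T(\Lambda)=0$ for all $\Lambda$ outside a countable set. For such $\Lambda$, choose $T_j\to\infty$ with $\sum_jD_{T_j}(\Lambda)<\infty$. Then for almost every $A$ we have $\Err_{T_j}(\phi_i,u_A\Lambda)\to0$ for all $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:projective}]
The map $h\mapsto h\Z^d$ has countable fibers, so we may assume that $\Lambda=h\Z^d$ satisfies the conclusion of Theorem~\ref{t:countable}. The polynomial $\det(h_{11}+Ah_{21})$ is not identically zero, because the first $m$ columns of $h$ are independent. By Lemma~\ref{l:polynomial}, $\pi_h(A)$ is therefore defined for almost every $A$. We have $u_Ah=bu_{\pi_h(A)}$ with $b\in G$ and $b_{12}=0$, so
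\[
g_tu_{\pi_h(A)}\Z^d=(g_tb^{-1}g_{-t})\,g_tu_A\Lambda .
\]
The factor $g_tb^{-1}g_{-t}$ converges in $G$ as $t\to\infty$. Thus for almost every $A$, the trajectory on the left enters every nonempty open set at arbitrarily large times.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sumset}]
By Lemma~\ref{l:examples}, $E$ carries a diffuse measure. By Theorem~\ref{t:projective}, there are $y\in F$ and $x\in E$ such that $x+y$ has a dense trajectory. This number is neither rational nor badly approximable.
\end{proof}

\section{Proof of Theorem \ref{t:convolution}}

Given $\epsilon>0$, let $K=K_0$ be as in Theorem~\ref{t:principle}. Let $B_1,\ldots,B_K$ be independent with law $\nu$. The map $B\mapsto u_B\Lambda$ has countable fibers, so the lattices $u_{B_k}\Lambda$ are almost surely distinct. The integral in Theorem~\ref{t:convolution} equals
\[
\E\left[\frac1K\sum_k\int\Err_T(\phi,u_Au_{B_k}\Lambda)\,d\mu(A)\right].
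\]
The quantity in brackets is bounded, and almost surely it is at most $\epsilon$ for large $T$. By Fatou's lemma, the upper limit of its expectation is at most $\epsilon$. \qed

\section{Proof of Theorem \ref{t:moran}}

In this section constants may also depend on $\Phi$. Let $\FF_p$ be generated by the $\eta_j$ with $\rho_j>2^{-p}$, let $A_p$ be the corresponding partial sum, and let $\xi_p=2^p(A-A_p)$. Then $\xi_p$ is independent of $\FF_p$, and
\[
\|\xi_p\|\leq c^{-2},\qquad\Var\ell(\xi_p)\geq c^3\|\ell\|^2.
\]
The derivatives $D_p=\Phi'(A_p)$ are $\FF_p$-measurable and lie in a compact set $\mathcal D$ of invertible linear maps of $\MM$. There is $c'>0$ such that $D\xi_p$ is $c'$-diffuse for all $p$ and all $D\in\mathcal D$, with respect to the shifted filtration.

Fix $\phi\in C_c(X)$ with $|\phi|\leq1$, and fix $\epsilon>0$.

\begin{claim}\label{cl:block}
Let $\KK\subset X$ be compact. If $N$ is sufficiently large, then
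\[
\E\,\Err_N(\phi,u_{D\xi_p}z)\leq4\epsilon\qquad\text{for all }z\in\KK,\ D\in\mathcal D,\ p\geq0.
\]
\end{claim}

\begin{proof}
Let $K=K_0(c',\phi,\epsilon)$, and let $q$ be a large integer. Write $D\xi_p=V+2^{-q}D\xi_{p+q}$. The two terms are independent, and
\begin{equation}\label{e:split}
a_{q+t}u_{D\xi_p}z=a_tu_{D\xi_{p+q}}(a_qu_Vz).
\end{equation}
The matrix $V$ is bounded and lies within $O(2^{-q})$ of $D\xi_p$. By Lemma~\ref{l:polynomial}, it falls in a given ball of radius $O(2^{-q})$ with probability $O(2^{-\kappa q})$. For $z\in\KK$ and $y\in X$, the possible values of $V$ for which $u_Vz$ is within $2^{-q}$ of $y$ are covered by $O_\KK(1)$ such balls, since the injectivity radius is bounded below on compact sets.

Let $V_1,\ldots,V_K$ be independent copies of $V$. We can thus fix $q$, independently of $z,D,p$, so that the lattices $u_{V_k}z$ are $2^{-q}$-separated with probability at least $1-\epsilon$. On this event $(a_qu_{V_k}z)_k$ belongs to a fixed compact set of tuples of distinct lattices. Apply Theorem~\ref{t:principle} to this tuple and to the law of $D\xi_{p+q}$, and average over the $V_k$. By \eqref{e:split}, the expectation in the claim is at most $\epsilon+2\epsilon+2q/N$ for large $N$.
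\end{proof}

Uniformly as $p\to\infty$ we have
\begin{equation}\label{e:linearize}
2^p\big(\Phi(A)-\Phi(A_p)\big)=D_p\xi_p+o(1).
\end{equation}
It follows that $\Phi(A)$ is diffuse, with approximations $\Phi(A_p)$ for $p\geq1$. Indeed, \eqref{e:linearize} gives the variance bound for all $p$ beyond some $p_0$. For smaller $p$ it follows from $\Var(\,\cdot\mid\FF_p)\geq\E[\Var(\,\cdot\mid\FF_{p_0})\mid\FF_p]$.

Put $z_0=\Lambda$ and $z_p=a_pu_{\Phi(A_p)}\Lambda$ for $p\geq1$. Let $f$ and $s_0$ be given by Lemma~\ref{l:height} for $\Phi(A)$. Let $N$ be any positive multiple of $s_0$, and put $v_j=f(z_{jN})^{1/2}$. By that lemma and Jensen's inequality, $\sup_j\E v_j^2<\infty$ and
\[
\E[v_{j+1}\mid\FF_{jN}]\leq v_j/\sqrt2+2.
\]
The strong law for martingale differences now gives $\limsup_J\frac1J\sum_{j<J}v_j\leq7$ almost surely. So if $\KK$ is the compact set $\{f\leq49/\epsilon^2\}$, then the set of $j$ with $z_{jN}\notin\KK$ almost surely has upper density at most $\epsilon$.

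Choose $N$ large enough for Claim~\ref{cl:block} to hold with this $\KK$, and put
\[
e_j=\Err_N(\phi,a_{jN}u_{\Phi(A)}\Lambda).
\]
By \eqref{e:linearize}, the claim, and the uniform continuity of $\phi$,
\[
\E[e_j\mid\FF_{jN}]\leq4\epsilon+2\cdot\mathbf 1[z_{jN}\notin\KK]+o(1)\qquad(j\to\infty).
\]
If $N$ is large, then replacing $A$ by $A_{(j+2)N}$ changes $e_j$ by at most $\epsilon$ and makes it $\FF_{(j+2)N}$-measurable. Applying the strong law to even and odd $j$ separately, we get
\[
\limsup_{T\to\infty}\Err_T(\phi,u_{\Phi(A)}\Lambda)\leq\limsup_{J\to\infty}\frac1J\sum_{j<J}e_j\leq8\epsilon
\]
almost surely. To finish, let $\epsilon\to0$ and let $\phi$ run over a countable dense set. \qed

\part{Diffuse measures}\label{p:diffuse}

\section{Examples and non-concentration}

\begin{lemma}\label{l:examples}
Every compactly supported absolutely friendly probability measure on $\MM$ is diffuse. Every uniformly perfect subset of $\R$ carries a diffuse measure.
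\end{lemma}

\begin{proof}
A compact subset of Euclidean space has nested finite Borel partitions $\mathcal Q_j$, $j\geq 0$, with the following property \cite[Theorem 2.1]{KRS}. Each piece of $\mathcal Q_j$ has diameter $O(4^{-j})$, and it contains all points of the set within a distance $\gtrsim4^{-j}$ of one of its points, its center. Apply this to the support of the measure. Let $\FF_p$ be generated by $\mathcal Q_{\lfloor p/2\rfloor}$, and for $p\geq1$ let $A_p$ be the center of the piece containing $A$. By doubling, the central ball carries a fixed share of the mass of its piece. By decay, half of that share lies at distance at least a fixed multiple of $2^{-p}$ from any given hyperplane. This gives \eqref{e:diffuse}.

Now let $E$ be uniformly perfect with constant $\beta\leq1$, and put $r_j=(\beta/10)^j$. Start at any $x_0\in E$. Given $x_j$, pick $y\in E$ with $\beta r_j\leq|x_j-y|\leq r_j$, and let $x_{j+1}$ be $x_j$ or $y$ according to a fair coin. The limit $A\in E$ is within $\beta r_j/9$ of $x_{j+1}$. So, given the first $j$ tosses, $|A-x_j|\leq2r_j$ and the variance of $A$ is at least $(\beta r_j/3)^2$. Let $\FF_p$ be generated by the first $j$ tosses, where $j$ is least with $r_j\leq2^{-p}$, and let $A_p=x_j$ for $p\geq1$.
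\end{proof}

For the rest of the paper $A$ is $c$-diffuse, with $\FF_p$, $A_p$ and $\xi_p$ as in Definition~\ref{d:diffuse}. The letter $\kappa$ denotes a positive exponent depending only on $m,n,c$, which we decrease finitely many times. The next lemma is a version of a standard property of absolutely friendly measures \cite{KLW}.

\begin{lemma}\label{l:polynomial}
Almost surely the following holds for all $p\geq0$ and $\eta>0$. If $F$ is a real polynomial on $\MM$ of degree at most $d$ whose largest coefficient has absolute value $1$, then
\[
\PP\big(|F(\xi_p)|\leq\eta\mid\FF_p\big)\lesssim\eta^\kappa.
\]
\end{lemma}

\begin{proof}
We condition on $\FF_p$ throughout. The matrix $\zeta_j=2^p(A_{p+j}-A_p)$ is $\FF_{p+j}$-measurable, and $\xi_p=\zeta_j+2^{-j}\xi_{p+j}$.

First let $H$ be an affine hyperplane, and let $E_j$ be the event that $\zeta_j$ is within $3\cdot2^{-j}/c$ of $H$. Then $E_{j+1}\subset E_j$. By \eqref{e:diffuse}, given $\FF_{p+j}$, the distance from $\xi_p$ to $H$ is at least $2^{-j}\sqrt c/2$ with probability at least $c^3/8$. When this happens $E_{j+j_0}$ fails, for a suitable $j_0=j_0(c)$. So $\PP(E_{j+j_0})\leq(1-c^3/8)\PP(E_j)$. If $\xi_p$ is within $2^{-j}$ of $H$, then $E_j$ holds. Hence $\xi_p$ is within $\eta$ of $H$ with probability $\lesssim\eta^\kappa$.

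We now use induction on the degree, assuming that $\eta$ is small. If all nonconstant coefficients of $F$ are below a small constant, then $|F(\xi_p)|\geq1/2$. Otherwise some partial derivative of $F$ has a coefficient $\gtrsim1$. By induction, the event $\|F'(\xi_p)\|\leq2\eta^{1/3}$ then has probability $\lesssim$ a positive power of $\eta$. Choose $j$ with $2^{-j}$ comparable to $\eta^{1/2}$. Outside that event we have $\|F'(\zeta_j)\|\geq\eta^{1/3}$, and
\[
F(\xi_p)=F(\zeta_j)+2^{-j}F'(\zeta_j)\xi_{p+j}+O(\eta).
\]
So $|F(\xi_p)|\leq\eta$ forces $\xi_{p+j}$ to lie within $O(\eta^{1/6})$ of an $\FF_{p+j}$-measurable hyperplane. The hyperplane estimate at level $p+j$ completes the proof.
\end{proof}

\section{Recurrence}

For $\Lambda\in X$ and integers $t,p\geq0$ we write
\[
x_t=a_tu_A\Lambda,\qquad z_p=a_pu_{A_p}\Lambda.
\]
When several lattices are considered, $x_t$ and $z_p$ carry the corresponding prime or superscript. The lattice $z_p$ is $\FF_p$-measurable, and
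\begin{equation}\label{e:future}
x_{p+s}=a_su_{\xi_p}z_p.
\end{equation}
The following construction is due to Eskin, Margulis and Mozes \cite{EMM}. We include the argument because our steps are not independent.

\begin{lemma}\label{l:height}
There are an integer $s_0\geq1$ and a continuous function $f:X\to[1,\infty)$, depending only on $m,n,c$, such that $f\gtrsim\lambda_1^{-\kappa}$ and
\[
\E[f(z_{p+s_0})\mid\FF_p]\leq\tfrac12f(z_p)+2\qquad(p\geq0).
\]
Consequently there is $t_0$, uniform for $\Lambda$ in a compact set, such that
\begin{equation}\label{e:moment}
\E\,\lambda_1(z_t)^{-\kappa}\lesssim1\quad\text{and}\quad\E\,\lambda_1(x_t)^{-\kappa}\lesssim1\qquad(t\geq t_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $0<i<d$ and $0\neq w\in\bigwedge^i\R^d$. The span of $Uw$ contains a nonzero $U$-fixed vector, and all such vectors lie in the sum of the expanding eigenspaces of $a_1$. So the projection of $u_\xi w$ to this sum is a nonzero polynomial map of $\xi$, of degree at most $d$. By linearity in $w$, it has a coefficient $\gtrsim\|w\|$.

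We have $z_{p+s}=gz_p$, where $g=u_{-\xi_{p+s}}a_su_{\xi_p}$. By Lemma~\ref{l:polynomial}, after halving $\kappa$ we can fix $s=s_0$ so that
\[
\E\big[\|gw\|^{-\kappa}\mid\FF_p\big]\leq\tfrac14\|w\|^{-\kappa}
\]
for all such $w$, with Euclidean norms. Let $\omega\geq 1$ bound the norms of $g$ and $g^{-1}$ on all exterior powers.

For $z\in X$ let $\delta_i(z)$ be the least covolume of a subgroup of rank $i$, and put $\alpha_i=\delta_i^{-\kappa}$, with $\alpha_0=\alpha_d=1$. Let $0<i<d$. If only one primitive subgroup of $z_p$ of rank $i$ has covolume at most $\omega^2\delta_i(z_p)$, then its image realizes $\delta_i(gz_p)$, and
\[
\E[\alpha_i(gz_p)\mid\FF_p]\leq\tfrac14\alpha_i(z_p).
\]
If there are two such subgroups $L$ and $L'$, we use the inequality
\[
\covol(L\cap L')\covol(L+L')\leq\covol(L)\covol(L')
\]
to get $\alpha_i(gz_p)\leq\omega^{3\kappa}\big(\alpha_{i-j}(z_p)\alpha_{i+j}(z_p)\big)^{1/2}$ for some $j\geq1$.

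Put $f=\sum_{i=0}^d\tau^{i(d-i)}\alpha_i$, where $\tau=1/(4d\omega^{3\kappa})$. Then
\[
\tau^{i(d-i)}(\alpha_{i-j}\alpha_{i+j})^{1/2}\leq\tau^{j^2}f\leq\tau f,
\]
and summing over $i$ gives the first assertion. Iterating it gives $\E f(z_{js_0})\leq2^{-j}f(\Lambda)+4$. This implies \eqref{e:moment}, because $z_t$ and $x_t$ differ from $z_{s_0\lfloor t/s_0\rfloor}$ by bounded elements of $G$.
\end{proof}

\part{Proof of the averaging principle}\label{p:proof}

\section{Pairs of trajectories}

For a $d\times d$ matrix $h$, define a polynomial map of $\MM$ by
\[
P_h(\xi)=h_{12}+\xi h_{22}-h_{11}\xi-\xi h_{21}\xi.
\]
Block multiplication gives
\begin{equation}\label{e:conjugation}
a_su_\xi\,h\,u_{-\xi}a_{-s}=
\begin{bmatrix}h_{11}+\xi h_{21}&2^sP_h(\xi)\\2^{-s}h_{21}&h_{22}-h_{21}\xi\end{bmatrix}.
\end{equation}
For a rank one matrix $\xi=vw^{\mathsf T}$ we have $\xi h_{21}\xi=(w^{\mathsf T}h_{21}v)\,\xi$. If $h_{21}\neq0$, then the scalar factor is nonzero for a dense set of pairs $(v,w)$. Therefore
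\begin{equation}\label{e:span}
h_{21}\neq0\quad\Longrightarrow\quad\operatorname{span}\{\xi h_{21}\xi:\xi\in\MM\}=\MM.
\end{equation}
The map $h\mapsto P_h$ is linear. By \eqref{e:span}, $P_h$ has a coefficient $\gtrsim\|h_{21}\|$. Moreover $P_h=0$ only for scalar $h$, since it implies $h_{12}=0$, $h_{21}=0$ and $h_{11}\xi=\xi h_{22}$ for all $\xi$.

We first show that when two trajectories are close, the lower left block of their displacement is rarely very small.

\begin{lemma}\label{l:pairs}
Let $\Lambda\neq\Lambda'$, and let $j\geq0$ be an integer. The probability that
\begin{equation}\label{e:aligned}
x'_t=hx_t\quad\text{for some $h\in G$ with $\|h-I\|\leq1$ and $\|h_{21}\|\leq2^{-j}$}
\end{equation}
is at most $O(2^{-\kappa j})+o(1)$ as $t\to\infty$. The term $o(1)$ is uniform over $c$-diffuse $A$ and over compact sets of pairs of distinct lattices.
\end{lemma}

\begin{proof}
Let $t\geq t_0+j$, with $t_0$ as in \eqref{e:moment}, and suppose that \eqref{e:aligned} holds. Let $p\geq t_0$ be the least integer with $2^{t-p}\|h_{21}\|\leq1$. Then $p\leq t-j$. Put
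\[
h'=a_{p-t}ha_{t-p},\qquad b=u_{-\xi_p}h'u_{\xi_p}.
\]
Then $\|h'-I\|\leq1$, and by \eqref{e:future} and \eqref{e:conjugation},
\begin{equation}\label{e:entry}
bz_p=z_p',\qquad\|b\|\lesssim1,\qquad\|P_b(\xi_p)\|=\|h'_{12}\|\leq2^{p-t}.
\end{equation}
If $p>t_0$, then minimality also gives $\|b_{21}\|=\|h'_{21}\|>1/2$.

Fix $p$ and condition on $\FF_p$. We count the $b\in G$ satisfying the first two conditions of \eqref{e:entry}. By Minkowski's second theorem, $z_p$ contains $d$ independent vectors of length $\lesssim\lambda_1(z_p)^{1-d}$. The difference of two distinct such matrices $b$ sends one of these to a nonzero vector of $z'_p$, whose length is $\gtrsim\lambda_1(z_p)$. So these matrices are at mutual distance $\gtrsim\lambda_1(z_p)^d$, and there are $\lesssim\lambda_1(z_p)^{-d^3}$ of them.

Suppose that $p>t_0$. By Lemma~\ref{l:polynomial}, the conditional probability that \eqref{e:entry} holds for some $b$ with $\|b_{21}\|>1/2$ is
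\[
\lesssim\min\big(1,\lambda_1(z_p)^{-d^3}2^{-\kappa(t-p)}\big)\leq\lambda_1(z_p)^{-\kappa}\,2^{-\kappa^2(t-p)/d^3}.
\]
Take expectations using \eqref{e:moment} and sum over $p\leq t-j$. After decreasing $\kappa$, the total is $O(2^{-\kappa j})$.

Suppose that $p=t_0$. The pair $(z_p,z'_p)$ lies in a fixed compact set of pairs of distinct lattices. Hence the possible $b$ are bounded in number and lie in a fixed compact subset of $G$. This subset contains no scalar matrix, because $\pm I$ fix every lattice. The largest coefficient of $P_b$ is therefore bounded below. By Lemma~\ref{l:polynomial}, the probability of \eqref{e:entry} tends to zero uniformly as $t\to\infty$.
\end{proof}

\section{Invariance from divergence}

In this section and the next, fix $\psi\in C_c(X)$ with $|\psi|\leq1$ such that
\begin{equation}\label{e:coboundary}
\sigma(\psi)=0\quad\text{for every finite $U$-invariant measure $\sigma$ on $X$}.
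\end{equation}
Fix a sequence $(f_i)_{i\geq1}$, dense in the unit ball of $C_c(X)$, with $f_1=\psi$. We call a random lattice $x$ \emph{$\theta$-independent} of a random matrix $\xi$ if
\[
\big|\operatorname{Cov}\big(\chi(\xi),f_i(x)\big)\big|\leq2^i\theta
\]
for all $i$ and all $1$-Lipschitz functions $\chi:\MM\to[-1,1]$.

\begin{lemma}\label{l:drift}
For all $C,\epsilon>0$ there is $\theta>0$ with the following property. Let $Z$ be a fixed $d\times d$ matrix with $\|Z\|\leq C$ and $\|Z_{21}\|\geq1$. Let $\xi\in\MM$ and $x,y\in X$ be random, and assume that:
\begin{enumerate}
\item[(i)] $\|\xi\|\leq C$, and $\PP(|F(\xi)|\leq\eta)\leq C\eta^\kappa$ for all $F$ and $\eta$ as in Lemma~\ref{l:polynomial};
\item[(ii)] $y=gx$ for a random $g\in G$ with $\|g-u_{P_Z(\xi)}\|\leq\theta$;
\item[(iii)] each of $x$ and $y$ is $\theta$-independent of $\xi$.
\end{enumerate}
Then $|\E\,\psi(x)|\leq\epsilon$.
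\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\theta\to0$. Pass to a subsequence along which the matrices $Z$ converge to a limit, again called $Z$, the laws of $\xi$ converge to a probability measure $\nu$, and the laws of $x$ and $y$ converge vaguely to finite measures $\sigma$ and $\sigma'$. Then $|\sigma(\psi)|\geq\epsilon$. By (i), $\nu$ gives zero mass to the zero set of any nonzero polynomial of degree at most $2$.

By (iii), the laws of $(\xi,x)$ and $(\xi,y)$ converge vaguely to $\nu\otimes\sigma$ and $\nu\otimes\sigma'$. By (ii) and uniform continuity, for all $\chi\in C_c(\MM)$ and $\phi\in C_c(X)$ we get
\[
\iint\chi(\xi)\,\phi(u_{P_Z(\xi)}x)\,d\sigma(x)\,d\nu(\xi)=\nu(\chi)\,\sigma'(\phi).
\]
Hence $u_{P_Z(\xi)}\sigma=\sigma'$ for $\nu$-almost every $\xi$. So $P_Z(\xi)$ lies almost surely in a single coset of the closed additive subgroup
\[
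H=\{B\in\MM:u_B\sigma=\sigma\}.
\]
Suppose that $H\neq\MM$. Then there is a nonzero linear functional $\ell$ with $\ell(H)\subset\Z$. The polynomial $\ell\circ P_Z$ takes only countably many values on a set of full $\nu$-measure, so it is constant. Its quadratic part $-\ell(\xi Z_{21}\xi)$ then vanishes identically, contradicting \eqref{e:span}. Thus $\sigma$ is $U$-invariant, and \eqref{e:coboundary} gives $\sigma(\psi)=0$, a contradiction.
\end{proof}

\section{Counting close pairs}\label{s:counting}

\begin{proposition}\label{p:main}
For every $0<\epsilon<1$ there is $K_0=K_0(c,\psi,\epsilon)$ such that if $K\geq K_0$ and $\Lambda_1,\ldots,\Lambda_K$ are distinct, then
\[
\frac1K\sum_{k=1}^K\E\left|\frac1T\sum_{t=0}^{T-1}\psi(x^k_t)\right|\leq9\epsilon+o(1)\qquad(T\to\infty).
\]
The term $o(1)$ is uniform over $c$-diffuse $A$ and over compact sets of $K$-tuples of distinct lattices.
\end{proposition}

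The proof occupies this section.

\subsection{Constants}
We make the following choices, in order.
\begin{itemize}
\item A compact set $\KK\subset X$ with $\PP(x_t\notin\KK)\leq\epsilon$ for $t\geq t_0$. By \eqref{e:moment} it can be chosen to depend only on $c$ and $\epsilon$.
\item A number $\theta\leq\epsilon$ as in Lemma~\ref{l:drift}, for a large constant $C=C(m,n,c)$, and an integer $L$ with $2^{1-L}/c\leq\theta/2$.
\item An integer $R\geq2$ with $\kappa R\geq2d^2+1$, where $\kappa$ is the exponent of Lemma~\ref{l:pairs}.
\item An integer $Q$ with
\begin{equation}\label{e:Q}
\frac{16R}{\epsilon\theta\sqrt Q}\leq\epsilon,\qquad\frac{2R}{\epsilon^2Q}\leq\epsilon.
\end{equation}
\item An integer $N_0\geq L$, large in terms of all of the above. We then put
\[
N_j=N_0(2R)^{j(Q+1)}\qquad(1\leq j\leq Q).
\]
\item The integer $K_0$, large in terms of all of the above.
\end{itemize}
At the cost of an error $O(N_Q/T)$, we assume that $N_Q$ divides $T$. We write $\overline\E$ and $\overline\PP$ for expectation and probability when $k\in\{1,\ldots,K\}$ and $t\in\{0,\ldots,T-1\}$ are also chosen uniformly and independently at random.

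\subsection{Choice of scales}
Put $\FF_p=\FF_0$ for $p<0$, and let $\sigma^k_{p,t}$ be the conditional law of $x^k_t$ given $\FF_p$. For each $i$, the sequence $\sigma^k_{p,t}(f_i)$ is a martingale in $p$. So the energy
\[
e(s)=\sum_i2^{-i}\,\overline\E\big[\sigma^k_{t-s,t}(f_i)^2\big]\in[0,1]
\]
is nonincreasing in $s$. Choose $j<Q$ such that $S_0=N_j$ and $S_1=N_{j+1}$ satisfy $e(S_0)-e(S_1)\leq1/Q$. Put
\[
\Delta^k_t=\sum_i2^{-i}\max_{S_0\leq s,s'\leq S_1}\big|\sigma^k_{t-s,t}(f_i)-\sigma^k_{t-s',t}(f_i)\big|.
\]
Doob's $L^2$ inequality and the Cauchy--Schwarz inequality give $\overline\E\Delta^k_t\leq4/\sqrt Q$. We say that $k$ is \emph{stable at time $t$} if
\[
\sup_p\E[\Delta^k_t\mid\FF_p]\leq\theta/2.
\]
This implies $\Delta^k_t\leq\theta/2$, because $\Delta^k_t$ is $\FF_{t-S_0}$-measurable. By Doob's maximal inequality,
\begin{equation}\label{e:unstable}
\overline\PP(k\text{ is not stable at time }t)\leq\frac8{\theta\sqrt Q}.
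\end{equation}

Next put $Y^k_t=\sigma^k_{t-S_0,t}(\psi)$. An \emph{$S$-block} is a set of integer times of the form $[rS,(r+1)S)$ with $r\in\Z$. For $S$ dividing $T$, let $W^k_S(t)$ be the average of $Y^k$ over the $S$-block containing $t$. Averaging over blocks is an orthogonal projection, so if $2RS$ divides $T$ then
\[
\overline\E\big(W^k_S(t)-W^k_{2RS}(t)\big)^2=\overline\E\,W^k_S(t)^2-\overline\E\,W^k_{2RS}(t)^2.
\]
Hence we can fix $S=S_0(2R)^i$, with $1\leq i\leq Q$, such that
\begin{equation}\label{e:blocks}
\overline\E\big(W^k_S(t)-W^k_{2RS}(t)\big)^2\leq1/Q.
\end{equation}
Note that $S_0+L\leq S$ and $2S\leq S_1$. The numbers $S_0$ and $S$ depend on the data, but they lie between $N_0$ and $N_Q$.

Let $\mathcal I=[t-RS,t+RS)$ be a $2RS$-block in $[0,T)$, with midpoint $t$. Write $W^k$ for the average of $Y^k$ over $\mathcal I$. We call $k$ \emph{regular} for $\mathcal I$ if:
\begin{enumerate}
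\item[(a)] $x^k_t\in\KK$;
\item[(b)] $k$ is stable at all but at most $\epsilon S$ times in $\mathcal I$;
\item[(c)] the average of $Y^k$ over each $S$-block in $\mathcal I$ is within $\epsilon$ of $W^k$.
\end{enumerate}
By \eqref{e:Q}, \eqref{e:unstable}, \eqref{e:blocks} and Markov's inequality, a random $k$ fails to be regular for a random block $\mathcal I$ with probability at most $3\epsilon+o(1)$.

\subsection{Close regular pairs}

\begin{claim}\label{cl:close}
Almost surely the following holds. Suppose that $k$ and $l$ are regular for $\mathcal I$, and that at its midpoint $t$ we have $x^l_t=hx^k_t$ with $h\in G$,
\[
\|h-I\|\leq2^{-2S},\qquad\|h_{21}\|\geq2^{-RS}.
\]
Then $|W^k|\leq5\epsilon$.
\end{claim}

\begin{proof}
Let $J$ be the integer with $2^{-J}\leq\|h_{21}\|<2^{1-J}$, so that $2S\leq J\leq RS$. The interval $[t-J+2S,\,t-J+4S)$ lies in $\mathcal I$ and contains an $S$-block $\mathcal I'$. Let $t'\in\mathcal I'$ be a time at which both $k$ and $l$ are stable. We will show that $|Y^k_{t'}|\leq2\epsilon$.

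Put $s=\lceil(t'-t+J)/2\rceil$ and $p=t'-s$. Then $S\leq s\leq2S$, and $t-p$ equals $J-s$ or $J-s+1$. In particular $0\leq p\leq t$. At time $p$ the two trajectories differ by $h'=a_{p-t}ha_{t-p}$. This conjugation multiplies the lower left block by $2^{t-p}$ and does not enlarge the others, so
\[
\|h'_{21}\|\geq2^{-s},\qquad\|h'-I\|\leq4\cdot2^{-s}.
\]
Put $b=u_{-\xi_p}h'u_{\xi_p}$ and $Z=2^s(b-I)$, using the value of $\xi_p$ at the outcome under consideration. Then
\[
z^l_p=bz^k_p,\qquad\|Z\|\lesssim1,\qquad\|Z_{21}\|\geq1.
\]

Now keep $p$, $t'$, $b$ and $Z$ fixed, and resample $A$ from its conditional distribution given $\FF_p$. This does not change $z^k_p$ or $z^l_p$. We check that Lemma~\ref{l:drift} applies to the resampled variables $\xi=\xi_p$, $x=x^k_{t'}$ and $y=x^l_{t'}$.

Condition (i) follows from \eqref{e:diffuse} and Lemma~\ref{l:polynomial}. For (ii), \eqref{e:future} gives $y=gx$ with $g=a_su_\xi bu_{-\xi}a_{-s}$. Since $2^sP_b=P_Z$, formula \eqref{e:conjugation} gives $\|g-u_{P_Z(\xi)}\|\lesssim2^{-s}$. This is at most $\theta$ because $s\geq N_0$ and $N_0$ is large.

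For (iii), the covariance to be estimated is
\[
\E\big[\chi(\xi_p)\big(f_i(x^k_{t'})-\sigma^k_{p,t'}(f_i)\big)\mid\FF_p\big].
\]
Replacing $\xi_p$ by the $\FF_{p+L}$-measurable matrix $2^p(A_{p+L}-A_p)$ changes it by at most $2^{1-L}/c\leq\theta/2$. After that we may condition on $\FF_{p+L}$. Both $s$ and $s-L$ lie in $[S_0,S_1]$, so the covariance has absolute value at most
\[
\frac\theta2+\E\big[\,|\sigma^k_{p+L,t'}(f_i)-\sigma^k_{p,t'}(f_i)|\mid\FF_p\big]
\leq\frac\theta2+2^i\,\E[\Delta^k_{t'}\mid\FF_p]\leq2^i\theta.
\]
The same argument applies to $l$. These estimates hold almost surely for all $p,t',i,\chi$ at once, since it suffices to consider countably many $\chi$.

Lemma~\ref{l:drift} gives $|\sigma^k_{p,t'}(\psi)|\leq\epsilon$. We return to the original outcome. Since $\psi=f_1$,
\[
|Y^k_{t'}|\leq\epsilon+2\Delta^k_{t'}\leq2\epsilon.
\]
By (b), this holds for all but $2\epsilon S$ times $t'\in\mathcal I'$. So the average of $Y^k$ over $\mathcal I'$ has absolute value at most $4\epsilon$, and (c) gives $|W^k|\leq5\epsilon$.
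\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{p:main}}
For a block $\mathcal I$ with midpoint $t$, let $\beta$ be the proportion of indices $k$ that are regular and satisfy $|W^k|>5\epsilon$. Partition $\KK$ into $M\lesssim_\KK2^{2Sd^2}$ Borel sets, such that any two lattices in one set differ by some $h\in G$ with $\|h-I\|\leq2^{-2S}$.

By the Cauchy--Schwarz inequality, there are at least $\beta^2K^2/M$ ordered pairs $(k,l)$ of these indices for which $x^k_t$ and $x^l_t$ lie in the same set. By Claim~\ref{cl:close}, each such pair has $\|h_{21}\|<2^{-RS}$. So either $k=l$, or the pair satisfies \eqref{e:aligned} with $j=RS$. Averaging over $\mathcal I$ and applying Lemma~\ref{l:pairs}, we get
\[
\overline\E\beta^2\leq M\Big(\frac1K+O(2^{-\kappa RS})+o(1)\Big)\lesssim_\KK\frac{2^{2N_Qd^2}}{K}+2^{-N_0}+o(1).
\]
With $N_0$ and then $K_0$ chosen large enough, this gives $\overline\E\beta\leq\epsilon+o(1)$. The average of $Y^k$ over $[0,T)$ is the average of the $W^k$ over all blocks $\mathcal I$, so
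\begin{equation}\label{e:Y}
\frac1K\sum_k\E\left|\frac1T\sum_{t<T}Y^k_t\right|\leq\overline\E|W^k|\leq5\epsilon+3\epsilon+\epsilon+o(1).
\end{equation}

It remains to replace $Y^k_t$ by $\psi(x^k_t)$. Fix $k$ and put $V_t=\psi(x^k_t)-Y^k_t$, so that $|V_t|\leq2$ and $\E[V_t\mid\FF_{t-S_0}]=0$. Let $t'\geq t+S_0$ and $p=t'-S_0$. The variable $\psi(a_tu_{A_p}\Lambda_k)-Y^k_t$ is $\FF_p$-measurable, hence orthogonal to $V_{t'}$. It differs from $V_t$ by at most
\[
\sup\big\{|\psi(u_Bx)-\psi(x)|:x\in X,\ \|B\|\leq2^{t-p}/c\big\}.
\]
So $\E[V_tV_{t'}]\to0$ uniformly as $t'-t\to\infty$, and $\frac1T\sum_{t<T}V_t\to0$ uniformly in $L^2$. Together with \eqref{e:Y}, this proves the proposition. \qed

\section{Proof of Theorem \ref{t:principle}}

We use the equidistribution of expanding horospheres, a consequence of mixing \cite[Proposition 2.2.1]{KM}: for $\phi\in C_c(X)$,
\begin{equation}\label{e:horosphere}
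\int_{[0,1]^{m\times n}}\phi(a_ru_Bx)\,dB\longrightarrow\int\phi\qquad(r\to\infty),
\end{equation}
uniformly for $x$ in compact subsets of $X$.

We may assume that $|\phi|\leq1$ and $\epsilon<1$. Replacing $\phi$ by $\int_0^1\phi\circ a_s\,ds$, it suffices to treat averages over integer times. Let $\KK$ be a compact set, depending only on $c$ and $\epsilon$, such that $\PP(x_t\notin\KK)\leq\epsilon$ for $t\geq t_0$. Fix an integer $r$ for which the left-hand side of \eqref{e:horosphere}, which we call $\widetilde\phi(x)$, is within $\epsilon$ of $\int\phi$ for all $x\in\KK$. The function
\[
\psi=\tfrac12\big(\phi\circ a_r-\widetilde\phi\big)
\]
belongs to $C_c(X)$, is bounded by $1$, and satisfies \eqref{e:coboundary}. Moreover
\[
\phi(x^k_{t+r})-\int\phi=2\psi(x^k_t)+\Big(\widetilde\phi(x^k_t)-\int\phi\Big),
\]
and for $t\geq t_0$ the last term has expected absolute value at most $3\epsilon$. By Proposition~\ref{p:main}, for $K\geq K_0(c,\psi,\epsilon)$ we obtain
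\[
\frac1K\sum_{k=1}^K\E\left|\frac1T\sum_{t<T}\phi(x^k_t)-\int\phi\right|\leq21\epsilon+o(1),
\]
with the required uniformity. Replacing $\epsilon$ by $\epsilon/22$ completes the proof. \qed

\end{document}
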